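\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoreme}{Th\'eor\`eme}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ncr}{\mathcal{N}_{\rm cr}}
\newcommand{\Nco}{\mathcal{N}_{\rm col}}
\newcommand{\dist}{\operatorname{dist}}

\title{The Boltzmann-Grad limit of the hard sphere gas\\
in a periodic tube, for large data and all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
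\maketitle

\begin{abstract}
We consider $N$ elastic spheres in a periodic tube whose length is comparable to the mean
free path, and whose width is of order $\sqrt N$ diameters. The diameter tends to $0$, and
then $N$ tends to infinity. For every initial density with finite energy and entropy, and on
every time interval, the empirical measure approaches the set of global weak solutions of the
nonlinear Boltzmann equation with one space variable and three velocity variables. These are
DiPerna-Lions solutions with integrable collision terms. The dynamics is deterministic, and
no smallness or regularity assumption is made.

\medskip
\selectlanguage{french}
\noindent{\bf R\'esum\'e. La limite de Boltzmann-Grad du gaz de sph\`eres dures dans un tube
p\'eriodique, pour de grandes donn\'ees et pour tout temps.}
On d\'eduit des lois de Newton des solutions faibles globales de l'\'equation de Boltzmann en
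g\'eom\'etrie plane, pour toute donn\'ee initiale d'\'energie et d'entropie finies.
\end{abstract}

\selectlanguage{french}
\section*{Version fran\c{c}aise abr\'eg\'ee}

Consid\'erons $N$ sph\`eres dures de diam\`etre $\varepsilon$ dans le tube (\ref{Tube}),
\'evoluant suivant (\ref{Newton}). Quand deux d'entre elles se croisent, leur mouvement
relatif est celui d'un point traversant une seule couche d'un gaz de Lorentz p\'eriodique.
L'issue du croisement est donn\'ee par l'application de transfert (\ref{Transfer}). Elle
d\'epend des phases (\ref{Phases}), qui oscillent \`a la fr\'equence $1/\varepsilon$. Nous
montrons que chaque collision renouvelle ces phases.

\begin{theoreme}
\`A $N$ fix\'e, lorsque $\varepsilon\to0^+$, les abscisses et les vitesses des sph\`eres
convergent en loi vers le processus de croisements d\'efini \`a la section \ref{S-Small}.
\end{theoreme}

En comparant ce processus \`a l'\'equilibre dans les deux sens du temps, on v\'erifie que le
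nombre de collisions par particule reste born\'e lorsque $N\to\infty$, voir (\ref{Counts}).
On en tire le r\'esultat principal.

\begin{theoreme}
Sous la seule hypoth\`ese (\ref{Data}), et pour tout $T>0$, la mesure empirique du gaz
s'approche, au sens de (\ref{Main}), de l'ensemble des solutions faibles globales de
l'\'equation de Boltzmann (\ref{Boltz}) v\'erifiant les in\'egalit\'es (\ref{HThm}).
\end{theoreme}

Les th\'eor\`emes de Lanford et de Deng, Hani et Ma valent tant que la solution est
r\'eguli\`ere. Aucune hypoth\`ese de ce type n'intervient ici. En contrepartie, la
g\'eom\'etrie est particuli\`ere, et $N$ cro\^it lentement devant $1/\varepsilon$.

\selectlanguage{english}
\section{The hard sphere gas in a periodic tube}
\label{S-Gas}

Fix $\lambda>0$. We place $N$ spheres of diameter $\varepsilon$ in the flat 3-dimensional torus
\begin{equation}
\label{Tube}
\T\times\varepsilon\Y\,,\qquad\hbox{where }\T=\R/\Z\,,\quad\Y=\R^2/L\Z^2\,,\quad
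L=\sqrt{N/\lambda}>6\,.
\end{equation}
The number of spheres per unit volume is $\lambda/\varepsilon^2$. This is the Boltzmann-Grad
scaling, with a mean free path of order $1/\lambda$; the constant $\lambda$ may be as large
as one likes. Denote the centers by $q_i=(x_i,\varepsilon y_i)$ and the velocities by
$v_i=(v_i^1,v_i^\perp)\in\R\times\R^2$. The spheres move freely until two of them touch. Their
velocities then become
\begin{equation}
\label{Newton}
v_i'=v_i-(u\cdot n)n\,,\quad v_j'=v_j+(u\cdot n)n\,,\qquad
\hbox{where }u=v_i-v_j\,,\quad n=(q_i-q_j)/\varepsilon\,.
\end{equation}
This flow is defined almost everywhere and preserves the Lebesgue measure \cite{Alexander}.
Let $f^{in}$ be a probability density on $\T\times\R^3$ such that
\begin{equation}
\label{Data}
\iint(|v|^2+|\log f^{in}|)f^{in}\,dxdv<\infty\,.
\end{equation}
At time $0$, draw the $(x_i,v_i)$ with density $f^{in}$ and the $y_i$ uniformly, all
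independently, and condition on the absence of overlaps. There is no other randomness.
The object of interest is the empirical measure
$$
\mu_t=\frac1N\sum_{i=1}^N\delta_{(x_i(t),v_i(t))}\,.
$$

Kinetic theory predicts that $\mu_t$ is close to a solution of the Boltzmann equation
\begin{equation}
\label{Boltz}
(\partial_t+v^1\partial_x)f=\lambda\big(Q^+(f)-Q^-(f)\big)\,,\qquad f\big|_{t=0}=f^{in}\,.
\end{equation}
Here, with $u=v-v_*$ and $v',v'_*=\frac12(v+v_*\pm|u|\sigma)$,
$$
Q^+(f)=\tfrac14\iint_{\R^3\times\Sp^2}|u|f'f'_*\,dv_*d\sigma\,,\qquad
Q^-(f)=f\mathcal Lf\,,\qquad\mathcal Lf=\pi\int_{\R^3}|u|f_*\,dv_*\,,
$$
and $f_*,f',f'_*$ are the values of $f(t,x,\cdot)$ at $v_*,v',v'_*$. Let $\mathcal S$ be the
set of nonnegative $f\in C(\R_+;L^1(\T\times\R^3))$ such that
$Q^\pm(f)\in L^1([0,T]\times\T\times\R^3)$ for all $T$, which solve (\ref{Boltz}) in the sense
of distributions, and which satisfy for all $t\ge0$
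\begin{equation}
\label{HThm}
\begin{gathered}
\iint|v|^2f(t)\le\iint|v|^2f^{in}\,,
\\
\iint f(t)\log f(t)+\frac\lambda{16}\int_0^t\!\!\int|u|(ff_*-f'f'_*)\log\frac{ff_*}{f'f'_*}
\,dxdvdv_*d\sigma ds\le\iint f^{in}\log f^{in}\,.
\end{gathered}
\end{equation}
Such an $f$ is absolutely continuous along almost every characteristic. It is therefore a
renormalized solution in the sense of DiPerna and Lions \cite{DL}.

In the whole space or in a cube, Lanford \cite{Lanford} derived the Boltzmann equation for a
fraction of the mean free time, and Illner and Pulvirenti \cite{IP} for all times near vacuum.
Deng, Hani and Ma \cite{DHM1,DHM2} reached every time interval on which the equation has a
regular solution with a pointwise Gaussian bound. See \cite{BGSS} for a survey, and
\cite{DJW,Hua} for extensions. For large data such a solution is not known to exist globally,
even in the case of (\ref{Boltz}). To our knowledge, the solutions that do exist globally have
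been obtained only from particles with \emph{random} collision rules, by Rezakhanlou
\cite{Rez}; see also \cite{CP,RT} for stochastic models on the line with finitely many
velocities.

We obtain them from the deterministic dynamics (\ref{Newton}). Denoting by $\dist$ the bounded
Lipschitz distance between measures, Theorem \ref{T-Main} asserts that, under the sole
assumption (\ref{Data}),
\begin{equation}
\label{Main}
\lim_{N\to\infty}\ \limsup_{\varepsilon\to0^+}\
\PP\Big(\inf_{f\in\mathcal S}\ \sup_{0\le t\le T}\dist(\mu_t,f(t))\ge\eta\Big)=0
\qquad\hbox{for all }T,\eta>0\,.
\end{equation}
The shape of the box and the order of the limits are both used in the proof. We get no rate,
and no information on a cubic box. Nor do we prove that $\mathcal S$ has only one element,
except when a regular solution exists (Proposition \ref{P-WS}).

Our starting point is the work of Caglioti and Golse \cite{CG} on the periodic Lorentz gas.
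They described that system by a transfer map depending on rapidly oscillating parameters, and
derived a kinetic equation from the hypothesis that the parameters of successive collisions
become independent. Marklof and Str\"ombergsson \cite{MS} established the limit
unconditionally, using the fact that a collision spreads a thin beam over an open set of
directions. Section \ref{S-Small} proves an independence property of this kind when the
obstacles are the other particles, which move and recoil.

\section{The transfer map}
\label{S-Transfer}

While two spheres pass each other, the rescaled relative position $z=(q_i-q_j)/\varepsilon$
moves as a point reflected by the unit balls centered on $\{0\}\times L\Z^2$. This is one layer
of a periodic Lorentz gas.

Given $u\in\R^3$ with $u^1\ne0$ and an \emph{offset} $y\in\Y$, consider the trajectory equal to
$(0,y)+su$ for large negative $s$. Call $(u,y)$ \emph{regular} if this trajectory has finitely
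many contacts with the balls, none of them tangential, and then leaves the layer $|z^1|\le1$.
For large positive $s$, it is then of the form $(0,y)+d(u,y)+su'$. This line meets the plane
$z^1=0$ at a point $(0,y')$. The transfer map is
\begin{equation}
\label{Transfer}
S(u,y)=(u',y')\,.
\end{equation}
We speak of a \emph{hit} if there is at least one reflection, and of a \emph{miss} otherwise.

We use the following standard facts on dispersing billiards (see for instance \cite{SC}).
Regular points form an open set of full measure, on which $S$ and $d$ are smooth. The map $S$
is one-to-one and preserves $|u^1|dudy$. Near a regular hit, $y\mapsto u'/|u|$ is a local
diffeomorphism into $\Sp^2$, because a plane wave front becomes strictly convex at its first
reflection and remains so.

The \emph{slopes} of the incoming and outgoing lines are $\alpha=|u^1|/|u|$ and
$\alpha'=|u'^1|/|u|$.

\begin{lemma}
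\label{L-Layer}
Fix $u$ such that $(u,y)$ is regular for almost every $y$, and let $y$ be uniform in $\Y$.

{\rm(i)} The probability of a hit is at most $\pi\lambda/(N\alpha)$.

{\rm(ii)} If $\alpha\ge3/L$, equality holds in {\rm(i)}, and the law of $u'/|u|$ given a hit is
within $3/L$ of the uniform law on $\Sp^2$ in total variation.

{\rm(iii)} If $a\ge3/L$, the probability that $\alpha'\le\min(\alpha,a)$ given a hit is at most
$a$.
\end{lemma}

\begin{proof}
For a hit, let $b$ be the impact parameter on the first ball, a point of the unit disk
orthogonal to $u$. Let $\alpha_1$ be the slope after the first reflection. The map
$y\mapsto b$ is one-to-one on the set of hits, and multiplies areas by $\alpha$. If $b$ is
uniform in the disk, the reflected direction is uniform on $\Sp^2$, so that $\alpha_1$ is
uniform in $[0,1]$. Hence the hits with $\alpha_1\le\beta$ have area at most
$\pi\beta/\alpha$. Taking $\beta=1$ gives (i).

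A line of slope at least $3/L$ stays in the layer over a length at most $2L/3<L-2$, and
therefore meets at most one ball. So $y\mapsto b$ is onto if $\alpha\ge3/L$, and there is no
second reflection if $\alpha_1\ge3/L$. This proves (ii), and also (iii) when $\alpha\ge a$.

Let $\alpha<a$. A reflection at a point $z$ adds a positive multiple of $z^1$ to the first
component of the velocity. If $\alpha_1>\alpha$, this component has therefore the sign of $z^1$
after the first reflection. The point then moves away from the plane $z^1=0$, and further
reflections increase the slope. Thus $\alpha'\le\alpha$ implies $\alpha_1\le\alpha$, which
happens on a set of area at most $\pi$. On the other hand, the set of hits contains an ellipse
with semi-axes $1$ and $\min(1/\alpha,L/2)$, embedded in $\Y$. The conditional probability in
(iii) is at most $\max(\alpha,2/L)\le a$.
\end{proof}

\section{The limit of vanishing diameter}
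\label{S-Small}

In this section $N$ is fixed. A pair $e=(i,j)$, with $i<j$ and relative velocity $u_e=v_i-v_j$,
\emph{crosses} when $x_i=x_j$. As long as both spheres fly straight, the offsets $y_i-y_j$ at
successive crossings form an arithmetic progression $y_e+m\Delta_e$, $m\ge1$. Its two
\emph{phases} are
\begin{equation}
\label{Phases}
y_e=y_i-y_j-\frac{X_es_e}\varepsilon\,,\qquad
\Delta_e=\hbox{sign}(u_e^1)\frac{s_e}\varepsilon\qquad\hbox{in }\Y\,,\qquad
\hbox{with }s_e=\frac{u_e^\perp}{u_e^1}\,.
\end{equation}
Here $X_e\in\,]-1,1[$ is the representative of $x_i-x_j$ such that $X_eu_e^1\ge0$.

The \emph{crossing process} is the following Markov process, on the extended phase space with
coordinates $(x_i,v_i)_i$ and $(y_e,\Delta_e)_e$.
\begin{itemize}
\item Initially, the phases are uniform in $\Y$, independent of each other and of the
$(x_i,v_i)$.
\item Between crossings, $\dot x_i=v_i^1$, and all other coordinates are constant.
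\item When $e=(i,j)$ crosses, $(u_e,y_e)$ is replaced by $S(u_e,y_e+\Delta_e)$, while $v_i+v_j$
is unchanged.
\item If this crossing is a hit, we call it a \emph{collision}. Then $\Delta_e$, and both phases
of every other pair containing $i$ or $j$, are drawn anew, uniformly and independently.
\end{itemize}
Each of these operations preserves absolute continuity. So, if the initial law has a density,
then by induction the state at each crossing has a density on $\bigcup_{i<j}\{x_i=x_j\}$. In
particular, almost surely, crossings occur one at a time and are regular. There is always a
next collision, since the multiples of almost every $\Delta\in\Y$ are dense.

\begin{theorem}
\label{T-Small}
Let $(x_i,v_i)_{i\le N}$ have an arbitrary probability density $F$ at time $0$, the $y_i$ being
drawn as in section \ref{S-Gas}. The crossing process has almost surely finitely many crossings
in each bounded time interval. As $\varepsilon\to0^+$, the coordinates $(x_i,v_i)_{i\le N}$ of
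the hard spheres converge in law to those of the crossing process, in the Skorokhod topology.
\end{theorem}

The difficulty is that one cannot perturb a collision without perturbing the whole past of the
gas. The idea is to perturb it while keeping fixed the positions at both ends of the time
interval. The past then hardly moves.

\begin{proof}
Both laws depend continuously on $F\in L^1$, and the probability of an initial overlap tends to
$0$. We may thus assume that $F$ is continuous with compact support.

\smallskip
\emph{Step 1: reduction to the phases.}
Let $\Theta_0$ be the list of initial phases, and $\Theta_n$ the list of those drawn at the
$n$-th collision. Up to its $n$-th collision, the crossing process is determined by
$$
Z_n=(x(0),v(0),\Theta_0,\ldots,\Theta_{n-1})\,.
$$
Call $Z_n$ \emph{regular} if, up to and including this collision, the crossings are regular and
occur at distinct positive times, and the $v_i^1$ remain pairwise distinct. Regular points form
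an open set of full measure.

For the hard spheres, an \emph{encounter} is a maximal time interval in which $x_i$ and $x_j$
are within $\varepsilon$ of each other, and during which these two spheres touch. Define
$\Theta_0$ by (\ref{Phases}) at time $0$, and $\Theta_n$ by (\ref{Phases}) at the end of the
$n$-th encounter. Suppose that the resulting $Z_n$ lies in a given compact set of regular
points, and that $\varepsilon$ is small. By induction on the crossings, the spheres then go
through the same crossings as the process driven by $Z_n$, with the same offsets and the same
velocities. Encounters last a time $O(\varepsilon)$, and the crossing times and the $x_i$ differ
by $O(\varepsilon)$.

It is therefore enough to prove that, for each $n$,
\begin{equation}
\label{Indep}
\hbox{the law of $Z_n$ converges to the product of $F\,dxdv$ and the uniform law.}
\end{equation}
Indeed, $F$ is bounded by a multiple of a Gibbs density. Under the Gibbs measure, the mean
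number of contacts per unit time is $O(N^2/L^2)$, uniformly in $\varepsilon$. So the probability
of $n$ encounters before time $T$ is $O(1/n)$, and (\ref{Indep}) transfers this bound to the
crossing process. It remains to deal with the intermediate velocities taken during an encounter
with several reflections. In the convergence statement, \emph{each encounter is regarded as a
single jump}: we keep the incoming velocities until it ends. With probability tending to $1$,
this convention affects at most two particles at any time $t\le T$.

We prove (\ref{Indep}) by induction, using Weyl's criterion. A character of $\Theta_n$ has the
form $\chi=\exp\big({\rm i}\sum_e(k_e\cdot y_e+k'_e\cdot\Delta_e)\big)$, with
$k_e,k'_e\in\frac{2\pi}L\Z^2$ and $k_e=0$ for the colliding pair. By (\ref{Phases}),
\begin{equation}
\label{Char}
\chi=\exp\Big({\rm i}\sum_{e=(i,j)}k_e\cdot(y_i-y_j)\Big)\exp({\rm i}\psi/\varepsilon)\,,\qquad
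\psi=\sum_ec_e\cdot s_e\,,\quad c_e=\pm k'_e-X_ek_e\,.
\end{equation}
If $\chi$ is nontrivial and $X_e$ is irrational whenever $k_e\ne0$, some $c_e$ is nonzero.

Recall that $\int g\,e^{{\rm i}\psi/\varepsilon}\to0$ if $g$ is integrable and $\psi$ is smooth
with $\nabla\psi\ne0$ almost everywhere: cut off the critical set and integrate by parts. The
same argument gives uniformity when $\psi$ ranges over a $C^2$-compact family of such functions.

For $\Theta_0$, fix the positions and integrate in $v$. On each region where the signs of the
$u_e^1$ are constant, $\psi$ is a rational function of $v$. It is not constant, since it has a
pole at $u_e^1=0$ if $c_e\ne0$. This proves (\ref{Indep}) for $n=1$.

\smallskip
\emph{Step 2: coordinates on the space of trajectories.}
Consider a hard sphere trajectory with $Z_n$ in a compact set $\mathcal K$ of regular points,
and lift the centers to $\R^3$. Let $(i_k,j_k)$ be the pair of the $k$-th encounter. Let $t_k$
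be the time at which its incoming straight lines cross, and $b_k\in\R^2$ a lift of their offset.
Set
$$
w=(v(0),t_1,b_1,\ldots,t_n,b_n)\in\R^{3N+3n}\,.
$$
Keep $q(0)$ and the list of pairs fixed. Then every nearby $w$ defines a system of broken lines,
as follows. At time $t_k$, the relative velocity $u_k$ of the $k$-th pair becomes $u'(u_k,b_k)$,
its relative position jumps by $\varepsilon d(u_k,b_k)$, and the motion of its center of mass is
unaffected. Define
$$
G_k(w)=(q_{i_k}-q_{j_k})(t_k-0)-\varepsilon(0,b_k)\,,\qquad
\G(w)=\big(G_1,\ldots,G_n;\ t_n,\ b_n,\ (q_l(t_n-0))_{l\ne i_n}\big)\,.
$$
The prescribed encounters really take place when all the $G_k$ belong to
$\Z\times\varepsilon L\Z^2$. The map $\G$ takes values in $\R^{3N+3n}$. It is smooth in
$(w,\varepsilon)$ up to $\varepsilon=0$, and depends on $q(0)$ only through an additive constant.

We claim that $D\G$ is invertible at $\varepsilon=0$. Let $\delta w$ be in its kernel, and let
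$\xi_l(t)$ and $\zeta_l(t)$ be the corresponding variations of $q_l(t)$ and $v_l(t)$. Then
$\delta t_n=0$, $\delta b_n=0$, and $\xi$ vanishes at times $0$ and $t_n-0$. Between the $t_k$,
$$
\frac d{dt}\sum_l\xi_l\cdot\zeta_l=\sum_l|\zeta_l|^2\,.
$$
(This is the usual monotone form of billiard theory \cite{SC}.) Let $k<n$, and mark by $\pm$
the values at $t_k\pm0$. For $l\in\{i_k,j_k\}$, the vector $p=\xi_l^\pm+\delta t_k\,v_l^\pm$
does not depend on the sign, because the lines are continuous when $\varepsilon=0$. It does not
depend on $l$ either, because $\delta G_k=0$. The jump of $\sum\xi_l\cdot\zeta_l$ at $t_k$ is
therefore
$$
p\cdot\sum_{l=i_k,j_k}(\zeta_l^+-\zeta_l^-)
-\delta t_k\sum_{l=i_k,j_k}(v_l^+\cdot\zeta_l^+-v_l^-\cdot\zeta_l^-)=0\,,
$$
by the conservation of momentum and energy. Hence $\zeta=0$ on $[0,t_n[$. In particular
$\delta v(0)=0$, and $\delta b_k=0$ since $b\mapsto u'(u_k,b)$ is an immersion. Finally, if
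$\xi=0$ before $t_k$, then $\delta G_k=\delta t_k\,u_k$, so that $\delta t_k=0$ and $\xi=0$
after $t_k$. This proves the claim. By compactness, $(D\G)^{-1}$ is bounded uniformly in
$Z_n\in\mathcal K$ and small $\varepsilon$.

For fixed $q(0)$ and fixed values of the $G_k$, the last $3N$ components of $\G$ are thus local
coordinates for $v(0)$. The matrix $\partial(G_k)_k/\partial(t_k,b_k)_k$ is block triangular,
and its diagonal blocks have determinants $\varepsilon^2u_k^1$. Compare the Jacobians of $\G$
and of $w\mapsto(G_1,\ldots,G_n;v(0))$. In the new coordinates, the measure $dv(0)$ has the
density
\begin{equation}
\label{Dens}
\varepsilon^{2n}\,|u_1^1|\cdots|u_n^1|\,/\,|\det D\G(w)|\,.
\end{equation}

\smallskip
\emph{Step 3: moving the last offset.}
Let $h\in\R^2$ with $|h|\le\rho$, where $\rho$ is small and independent of $\varepsilon$. By the
inverse function theorem, there is a unique $w_h$ near $w$ such that $\G(w_h)$ is obtained from
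$\G(w)$ by adding $h$ to the component $b_n$. Now $b_n$ enters the other components of $\G$
only through the term $-\varepsilon(0,b_n)$ of $G_n$. Hence all components of $w_h-w$ other than
$b_n$ are $O(\varepsilon|h|)$.

The straight lines followed before $t_n$ thus move by $O(\varepsilon|h|)$, and $Z_n$ moves by
$O(|h|)$ in view of (\ref{Phases}). Misses remain misses and the $G_k$ are unchanged, so that
$w_h$ is again a hard sphere trajectory. This defines a map $T_h$ on the initial data with
$Z_n\in\mathcal K$, which is inverted by $T_{-h}$.

In the coordinates of Step 2, $T_h$ is a translation. The density (\ref{Dens}), as a function of
$w$, does not involve $b_n$. Hence $T_h$ has Jacobian $1+O(\varepsilon)$. Moreover it fixes
$q(0)$, and moves $v(0)$ by $O(\varepsilon)$. Let $\Phi$ be continuous and supported in the
interior of $\mathcal K$. For $\rho$ small enough, we conclude that
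\begin{equation}
\label{Invar}
\E\big[\Phi(Z_n)\chi(\Theta_n)\big]
=\E\big[\one_{Z_n\in\mathcal K}\,\big(\Phi(Z_n)\chi(\Theta_n)\big)\circ T_h\big]+o(1)
\qquad\hbox{as }\varepsilon\to0^+\,,
\end{equation}
uniformly in $|h|\le\rho$.

\smallskip
\emph{Step 4: the new phases.}
Let $\chi$ be nontrivial. Write $(i,j)=(i_n,j_n)$, and set
$$
V=\tfrac12(v_i+v_j)\,,\qquad R=\tfrac12|u_n|\,,\qquad\sigma(h)=u'(u_n,b_n+h)/|u_n|\,,
$$
all computed on the unperturbed trajectory. After applying $T_h$, the outgoing velocities of $i$
and $j$ are $V\pm R\sigma(h)+O(\varepsilon|h|)$. The other velocities, and the positions of all
outgoing lines at time $t_n$, have moved by $O(\varepsilon|h|)$. By (\ref{Char}),
$$
\chi(\Theta_n)\circ T_h=c\,e^{{\rm i}\psi(\sigma(h))/\varepsilon}+O(\rho)\,,\qquad
\psi(\sigma)=\sum_ec_e\cdot\frac{\sigma^\perp-\gamma_e^\perp}{\sigma^1-\gamma_e^1}\,,
$$
where $|c|=1$, and neither $c$ nor the $c_e$ depend on $h$. Here $\gamma_e=(v_l-V)/R$ for the
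pair $\{i,l\}$, $\gamma_e=-(v_l-V)/R$ for the pair $\{j,l\}$, and $\gamma_e=0$ for $\{i,j\}$.

For $Z_n$ in an open set of full measure, the $\gamma_e^1$ are distinct and some $c_e$ is
nonzero. Choose $\mathcal K$ inside this set. The derivative of $\psi$ under rotations about the
first axis is
$$
\sigma^\perp\wedge\sum_e\frac{c_e}{\sigma^1-\gamma_e^1}\,,
$$
which is nonzero almost everywhere. Since $h\mapsto\sigma(h)$ is a local diffeomorphism, the
average of $e^{{\rm i}\psi(\sigma(h))/\varepsilon}$ over $|h|\le\rho$ tends to $0$, uniformly on
$\mathcal K$. Besides, $\Phi(Z_n)\circ T_h-\Phi(Z_n)$ tends to $0$ uniformly with $\rho$.

Average (\ref{Invar}) in $h$, then let $\varepsilon\to0^+$ and finally $\rho\to0^+$. We find
that $\E[\Phi(Z_n)\chi(\Theta_n)]\to0$. By the induction hypothesis, this extends to all bounded
continuous $\Phi$. This is (\ref{Indep}) for $n+1$.
\end{proof}

Let $M$ be a centered Maxwellian probability density on $\R^3$, and let $\PP^{eq}$ be the law of
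the crossing process when $F=M^{\otimes N}$. The corresponding hard sphere system is stationary
and reversible. By Theorem \ref{T-Small}, the same is true in the limit:
\begin{equation}
\label{Rev}
\hbox{under $\PP^{eq}$, the paths $(x,v)(s)$ and $(x,-v)(t-s)$, $0\le s\le t$, have the same law.}
\end{equation}

\section{The number of collisions}
\label{S-Count}

From now on, $\PP$ is the law of the crossing process with $F=(f^{in})^{\otimes N}$, and
$N\to\infty$. We fix $T>0$, and denote by $\Ncr$ and $\Nco$ the numbers of crossings and of
collisions in $[0,T]$. Constants $C$ may depend on $f^{in}$, $\lambda$ and $T$. The abbreviation
w.h.p. means that the $\PP$-probability tends to $1$.

The event $\mathcal E=\{\frac1N\sum|v_i|^2\le1+\iint|v|^2f^{in}\}$ does not depend on time, and
holds w.h.p. We work on it throughout. Set $H=\iint f^{in}\log(f^{in}/M)$. By the law of large
numbers, $\frac1N\log(d\PP/d\PP^{eq})\to H$ in $\PP$-probability. Markov's inequality then gives
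a comparison principle in the spirit of \cite{GPV}: for $\Xi\ge0$ and each $\eta>0$,
\begin{equation}
\label{Compare}
\E^{eq}[\Xi\one_{\mathcal E}]\le e^{o(N)}\quad\Longrightarrow\quad
\log\Xi\le(H+\eta)N\quad\hbox{w.h.p.}
\end{equation}

A crossing is called \emph{repeated} if the last collision of each of the two particles was with
the other one, and \emph{fresh} otherwise. By the \emph{past}, we mean the path of $(x,v)$ so
far, the offsets of its collisions, and the phase $\Delta_e$ drawn for the colliding pair at each
of them.

\begin{lemma}
\label{L-Fresh}
At a fresh crossing, the conditional law of the offset given the past has density
$1+O(N^{-1/2})$ with respect to the uniform law. At a collision, given the past and the outgoing
velocities, the probability that the new $\Delta_e$ would make the pair collide again before time
$T$, if left alone, is $O(N^{-1/2})$.
\end{lemma}

\begin{proof}
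By Lemma \ref{L-Layer} (i), the probability $p$ that a uniform offset is a hit satisfies
$T|u^1|p\le\pi\lambda T|u|/N=O(N^{-1/2})$ on $\mathcal E$.

Consider a fresh crossing, the $m$-th since the phases $(y,\Delta)$ of the pair were drawn. Then
$m-1\le T|u^1|$. These phases have influenced the past only through the fact that $y+m'\Delta$
was a miss for $1\le m'<m$. Each of these offsets is uniform and independent of $y+m\Delta$. So,
given $y+m\Delta$, they are all misses with probability at least $1-(m-1)p$. Bayes' formula gives
the first assertion.

For the second one, at most $T|u'^1|$ offsets $y'+m\Delta_e$ are involved, and each is uniform.
\end{proof}

Let $\omega(\ell)$ be the supremum, over $t\le T$ and $x\in\T$, of the proportion of particles
within distance $\ell$ of $x$ at time $t$.

\begin{lemma}
\label{L-Mass}
For each $\ell\in\,]0,\frac16[$, one has $\omega(\ell)\le(H+3)/|\log\ell|$ w.h.p.
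\end{lemma}

\begin{proof}
All speeds are $O(\sqrt N)$. Hence there is a deterministic list of $O(\sqrt N)$ pairs, each made
of a time and an interval of length $6\ell$, such that $N\omega(\ell)$ is at most the largest of
the corresponding particle numbers $n_k$. Under $\PP^{eq}$, the positions at a given time are
independent and uniform, so that $\E^{eq}[\ell^{-n_k}]\le7^N$. Apply (\ref{Compare}) to
$\Xi=7^{-N}\sum_k\ell^{-n_k}$.
\end{proof}

The next lemma is deterministic, and bounds crossings in terms of collisions. It relies on an
interaction functional, like those of Bony \cite{Bony} and Cercignani \cite{Cer}. The use of the
entropy to make the mass locally small goes back to Tartar \cite{Tartar}.

\begin{lemma}
\label{L-Cross}
Let $I=[t_0,t_1]\subset[0,T]$ contain $n_I$ collisions. For each pair $e$, let
$g_e:I\to\{0,1\}$ change its value only at collisions involving a member of $e$. Let $P(t)$ be
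the set of pairs with $g_e(t)=1$ whose members are within distance $\ell<\frac16$. Then the
number of crossings in $I$ with $g_e(t-0)=1$ is at most
$$
\#P(t_0)+\frac1\ell\int_I\sum_{e\in P(t)}|u_e^1|\,dt+2N\omega(\ell)\,n_I\,.
$$
\end{lemma}

\begin{proof}
Let $D_e=1-|X_e|$ be the relative distance that the pair has to travel before its next crossing.
Consider $\sum_eg_e(1-D_e/\ell)_+\ge0$. Its initial value is at most $\#P(t_0)$. Between
crossings, its derivative is at most $\frac1\ell\sum_{P(t)}|u_e^1|$. At each crossing to be
counted, the term of the crossing pair drops from $1$ to $0$. At a collision, at most
$2N\omega(\ell)$ other terms change, each by at most $1$.
\end{proof}

Conversely, crossings of slope $\alpha>a$ produce few collisions. Let $B$ be a set of pairs of
velocities, and let $\Ncr(B)$ count the crossings with incoming velocities in $B$. Let $n$ count
those which are fresh collisions with $\alpha>a$. By Lemmas \ref{L-Layer} and \ref{L-Fresh},
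$\exp(n-\frac{4\pi\lambda}{aN}\Ncr(B))$ is a supermartingale for large $N$. Hence
\begin{equation}
\label{Steep}
n\le\frac{4\pi\lambda}{aN}\Ncr(B)+\sqrt N\qquad\hbox{w.h.p.}
\end{equation}

This says nothing about two particles travelling side by side, with nearly equal $v^1$. Such
collisions are controlled by time reversal, which turns an unlikely incoming direction into an
unlikely outgoing one. This is a particle counterpart of the use of the entropy production in
\cite{Cer}. Let $\mathcal N_a$ be the number of collisions which either satisfy
$\min(\alpha,\alpha')\le a$, or are repeated for one of the two directions of time.

\begin{proposition}
\label{P-Count}
For each $a\in\,]0,\frac12[$ and each $V>36$, w.h.p.
\begin{equation}
\label{Counts}
\Nco\le CN\,,\qquad\Ncr\le CN^2\,,\qquad\mathcal N_a\le\frac{CN}{|\log a|}\,,\qquad
\Ncr\big(\max(|v|,|v_*|)>V\big)\le\frac{CN^2}{\log V}\,,
\end{equation}
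where $C$ is independent of $a$ and $V$.
\end{proposition}

\begin{proof}
Let $A$ be the number of collisions which are repeated or satisfy $\alpha'\le\min(\alpha,a)$.
Give a mark to each fresh collision with $\alpha'\le\min(\alpha,a)$. Give another mark to each
collision for which the event in the second assertion of Lemma \ref{L-Fresh} occurs. Every
repeated collision follows its own mark of the second kind, so that there are at least $A$ marks.

Given the past, and given that the current crossing is a collision, Lemmas \ref{L-Layer} (iii)
and \ref{L-Fresh} show that its number $k$ of marks satisfies
$$
\E^{eq}[a^{-k}\,|\,\hbox{past, hit}]\le(1+2)\big(1+O(N^{-1/2})/a\big)\le4
\qquad\hbox{for large }N\,.
$$
Multiplying over the crossings gives
$\E^{eq}[a^{-A}4^{-\Nco}\one_{\mathcal E}]\le1$. This inequality involves only the path of
$(x,v)$. By (\ref{Rev}), it also holds for the number $A^*$ defined in the same way from the
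reversed path. If $\min(\alpha,\alpha')\le a$, then $\alpha'\le\min(\alpha,a)$ or
$\alpha\le\min(\alpha',a)$. Hence $\mathcal N_a\le A+A^*$. By the Cauchy-Schwarz inequality and
(\ref{Compare}),
\begin{equation}
\label{Flat}
\tfrac12|\log a|\,\mathcal N_a\le\Nco\log4+(H+1)N\qquad\hbox{w.h.p.}
\end{equation}

Take first $a=4^{-4}$, so that $\mathcal N_a\le\frac12\Nco+CN$. The other collisions are bounded
by (\ref{Steep}). Since $\Nco$ is finite, we obtain w.h.p.
$$
\Nco\le C\Ncr/N+CN\,.
$$
On the other hand, Lemma \ref{L-Cross} with $g_e=1$ gives
$$
\Ncr\le CN^2/\ell+2N\omega(\ell)\Nco\,.
$$
By Lemma \ref{L-Mass}, we can fix $\ell$ so small that these two inequalities imply the first two
bounds in (\ref{Counts}). The third one then follows from (\ref{Flat}).

For the last bound, let $g_e=1$ when one of the two speeds exceeds $V$. On $\mathcal E$, one has
$\sum g_e\le CN^2/V^2$ and $\sum g_e|u_e^1|\le CN^2/V$. Apply Lemmas \ref{L-Mass} and
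\ref{L-Cross} with $\ell=V^{-1/2}$.
\end{proof}

\section{The Boltzmann-Grad limit of the hard sphere dynamics}
\label{S-Limit}

We can now prove the main result. It requires no information on the solutions of (\ref{Boltz}),
not even their existence.

\begin{theorem}
\label{T-Main}
Let $\lambda>0$, and let $f^{in}$ be any probability density satisfying (\ref{Data}). Then
$\mathcal S$ is not empty, and the hard sphere gas (\ref{Tube})-(\ref{Newton}) satisfies
(\ref{Main}). In particular, there are numbers $\varepsilon_N>0$ such that, for every $T>0$,
$$
\inf_{f\in\mathcal S}\ \sup_{0\le t\le T}\dist(\mu_t,f(t))\to0\quad
\hbox{in probability as $N\to\infty$ with $0<\varepsilon\le\varepsilon_N$.}
$$
\end{theorem}

\begin{proof}
The infimum in (\ref{Main}) is an upper semicontinuous function of the path in the Skorokhod
topology, since each $f\in\mathcal S$ is continuous in time. Regarding each encounter as a single
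jump changes it by $O(1/N)$. By Theorem \ref{T-Small}, it is enough to show that this infimum
tends to $0$ in probability for the crossing process. The last assertion then follows by a
diagonal argument.

Count each crossing twice, once for each ordering of the two particles, and set
$$
\Gamma_N=\frac1{N^2}\sum_{\rm crossings}\delta_{(t,x,v,v_*)}\,,\qquad
K_N=\frac1N\sum_{\rm collisions}\delta_{(t,x,v,v_*,\sigma)}\,,
$$
where $v,v_*$ are the incoming velocities and $\sigma=u'/|u|$. By (\ref{Counts}), their masses on
$[0,T]$ are bounded w.h.p.

\smallskip
\emph{Step 1: from crossings to collisions.}
Let $\Phi(t,x,v,v_*,\sigma)$ be continuous, with compact support in $\{u^1\ne0\}$, and set
$\Pi\Phi=\frac\lambda{4\alpha}\int_{\Sp^2}\Phi\,d\sigma$. By Lemmas \ref{L-Layer} (ii) and
\ref{L-Fresh}, one has uniformly over fresh crossings
\begin{equation}
\label{Rate}
\E[\Phi\one_{\rm hit}\,|\,\hbox{past}]=\tfrac1N\big(\Pi\Phi+o(1)\big)\,.
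\end{equation}
The associated martingale, divided by $N$ and stopped after $CN^2$ crossings, has variance
$O(1/N)$. Repeated collisions number $o(N)$ in probability, by (\ref{Counts}). Repeated crossings
with speeds at most $V$ number at most $2VT\Nco=O(N)$. Therefore
\begin{equation}
\label{Thin}
K_N(\Phi)-\Gamma_N(\Pi\Phi)\to0\qquad\hbox{in probability.}
\end{equation}

We also need the exponential form of (\ref{Rate}) in reversed time. Let
$\phi\in C_c(\T\times\R^3)$. Let $\Psi$ be continuous, symmetric in the two particles, and
compactly supported in $\{u^1\ne0,\ \sigma^1\ne0\}$ and in the time interval $]0,t[$. Let
$\Psi^*$ be its composition with the involution $(v,v_*,\sigma)\mapsto(v',v'_*,u/|u|)$.

Under $\PP^{eq}$, the particles at time $t$ are independent with density $M$, and (\ref{Rate})
applies to the reversed path by (\ref{Rev}). Since $\log(1+z)\le z$, the variable
$$
\Xi=\exp\Big(N\mu_t(\phi)-N\log\iint e^\phi M
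+\sum\Big[\Psi\one_{\rm hit}-\tfrac1N\Pi(e^{\Psi^*}-1)-\tfrac1No(1)\Big]\Big)
$$
satisfies $\E^{eq}[\Xi\one_{\mathcal E}]\le1$, for a suitable deterministic $o(1)$. Here the sum
runs over the crossings in $[0,t]$ that are fresh in reversed time, and $\Pi(e^{\Psi^*}-1)$ is
evaluated at their outgoing velocities. These differ from the incoming ones at only $\Nco$
crossings. Repeated crossings are negligible as above. So (\ref{Compare}) gives, for each
$\eta>0$,
\begin{equation}
\label{Dual}
\mu_t(\phi)-\log\iint e^\phi M+\tfrac12K_N(\Psi)-\tfrac12\Gamma_N\big(\Pi(e^{\Psi^*}-1)\big)
\le H+\eta\qquad\hbox{w.h.p.}
\end{equation}

\smallskip
\emph{Step 2: extraction.}
Put all values of $N$ on one probability space. Restrict $T,t,a,\ell,V,\eta$ and the temperature
of $M$ to dyadic values, the test functions to countable dense families, and $B$ in (\ref{Steep})
to the countably many sets used below. Every subsequence has a further subsequence along which,
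almost surely, all the statements made w.h.p. hold for large $N$, the limit (\ref{Thin}) holds,
and $\mu_0\to f^{in}$ together with its energy.

Fix such a realization. It is enough to show that every subsequence has a further subsequence
along which $\mu_t$ converges, locally uniformly in $t\ge0$, to an element of $\mathcal S$.

Cut time into intervals of length $\tau=2^{-m}$. Let $g_N^m(t)\le\mu_t$ be the part of $\mu_t$
made of the particles having no collision in the interval that contains $t$. It is transported
freely in each interval. The energy is bounded, so we may assume that $\mu_t$ converges narrowly
at each dyadic time, and that $g_N^m(t)\to g^m(t)$ narrowly for all $m$ and $t$.

By (\ref{Dual}) with $\Psi=0$, the limit of $\mu_t$ at a dyadic time has finite entropy relative
to $M$. It therefore has a density, and so does each $g^m(t)$. The sequence $g^m$ is
nondecreasing. By (\ref{Counts}),
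$$
\int_0^T\Big(1-\iint g^m(t)\Big)dt\le C2^{-m}\,.
$$
Set $f=\sup_mg^m$. For almost every $t$, this is a probability density, and $\mu_t\to f(t)$.

\smallskip
\emph{Step 3: the limit of $\Gamma_N$.}
Let $\Phi(t,x,v,v_*)$ be continuous, and vanish unless $t\le T$ and both speeds are at most $V$.
Let $I$ be one of the intervals of length $\tau$. Apply Lemma \ref{L-Cross} with $\ell=\tau$,
taking $g_e=1$ when both speeds are at most $V$ and some member of $e$ has a collision in $I$.
Then $\#P(t)\le2n_IN\omega(\tau)$, and the number of such crossings is at most
$(4+4V)n_IN\omega(\tau)$. Summing over $I$, we see that their contribution to $\Gamma_N(\Phi)$
is $O(1/m)$.

The remaining crossings in $I$ involve two particles that fly freely throughout $I$. Let $t_0$ be
the left endpoint of $I$. Their contribution is the integral, against
$g_N^m(t_0)\otimes g_N^m(t_0)$, of the sum of $\Phi$ over the crossings in $I$ of two straight
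lines. This function of two lines is bounded. It is continuous unless the lines meet at an
endpoint of $I$, which is a Lebesgue negligible condition. Since $g^m(t_0)$ has a density, the
integral converges. Taking the crossing time as a new variable, its limit is
$$
\int_I\int\Phi\,|u^1|\,g^mg^m_*\,dxdvdv_*dt\,.
$$
Let $m\to\infty$. By monotone convergence,
\begin{equation}
\label{LimGamma}
\Gamma_N\to\Gamma=|u^1|ff_*\,dtdxdvdv_*\qquad\hbox{vaguely,}
\end{equation}
and $\Gamma$ has finite mass on $[0,T]$.

\smallskip
\emph{Step 4: the Boltzmann equation.}
By (\ref{Thin}) and (\ref{LimGamma}),
\begin{equation}
\label{LimK}
K_N\to K=\tfrac\lambda4|u|ff_*\,dtdxdvdv_*d\sigma
\end{equation}
vaguely on $\{u^1\ne0\}$. Consider, for $t\le T$, the compact set where $\alpha\ge a$, $|u|\ge r$
and both speeds are at most $V$. By (\ref{Steep}) and (\ref{Counts}), the mass of $K_N$ outside
this set is asymptotically at most
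$$
\frac C{|\log a|}+\frac Ca\Big(\frac1{\log V}+\Gamma(t\le T,\ |u|\le r)\Big)\,.
$$
This is arbitrarily small if one chooses first $a$, and then $V$ and $r$ (dyadic). Hence
(\ref{LimK}) holds narrowly on $[0,T]$. In particular $K$ has finite mass there, which means that
$Q^\pm(f)\in L^1([0,T]\times\T\times\R^3)$.

Let $\psi(t,x,v)=\psi_0(x-tv^1,v)$, with $\psi_0$ bounded and continuous. Then
$$
\mu_t(\psi(t))=\mu_0(\psi_0)+\int_{s\le t}\big(\psi(s,x,v')-\psi(s,x,v)\big)\,dK_N\,.
$$
Since $K$ has no atom in time, the right-hand side converges locally uniformly in $t$. Hence,
after modifying $f$ on a negligible set of times, $\mu_t\to f(t)$ locally uniformly, and
$$
f(t,x+tv^1,v)=f^{in}(x,v)+\lambda\int_0^t\big(Q^+(f)-Q^-(f)\big)(s,x+sv^1,v)\,ds\,.
$$
Thus $f\in C(\R_+;L^1)$, and $f$ solves (\ref{Boltz}).

\smallskip
\emph{Step 5: energy and entropy.}
The energy inequality follows from the conservation of energy for the particles, by lower
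semicontinuity. Next, set $K^*=\frac\lambda4|u|f'f'_*\,dtdxdvdv_*d\sigma$. Passing to the limit in
(\ref{Dual}), we get for dyadic $t$
$$
\Big(\iint\phi f(t)-\log\iint e^\phi M\Big)+\frac12\Big(K(\Psi)-K^*(e^\Psi-1)\Big)\le H\,.
$$
The supremum of the first term over $\phi$ is $\iint f(t)\log(f(t)/M)$. The supremum of the
second term over $\Psi$ is
$$
\frac\lambda8\int_0^t\!\!\int|u|\Big(ff_*\log\frac{ff_*}{f'f'_*}-ff_*+f'f'_*\Big)\,.
$$
After symmetrization between incoming and outgoing velocities, this is the entropy production in
(\ref{HThm}). Letting the temperature of $M$ tend to infinity removes the energy terms from the
two relative entropies. This proves (\ref{HThm}) at dyadic times, and then at all times by lower
semicontinuity. Hence $f\in\mathcal S$.
\end{proof}

When (\ref{Boltz}) has a regular solution, Theorem \ref{T-Main} gives convergence to that
solution, which is the usual propagation of chaos. This comes from a weak-strong uniqueness
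principle of the type introduced by Lions \cite{Lions}. Its proof in the class $\mathcal S$ is
short. We write $\langle v\rangle^2=1+|v|^2$ and $Q=Q^+-Q^-$.

\begin{proposition}
\label{P-WS}
Let $g\in C([0,T];L^1)$ be a nonnegative solution of (\ref{Boltz}) such that
$\int\langle v\rangle^3g\,dv$ is bounded on $[0,T]\times\T$. Then every $f\in\mathcal S$ is equal
to $g$ on $[0,T]$.
\end{proposition}

\begin{proof}
Set $k=\min(f,g)$. One has $Q^+(k)\le Q^+(f)$ and $Q^+(k)\le Q^+(g)$. Where $g>f$, one has
$Q^-(f)\le Q^-(k)+g\mathcal L(f-k)$. Where $g\le f$, one has $Q^-(g)-Q^-(k)=g\mathcal L(g-k)$.
Therefore
$$
(\partial_t+v^1\partial_x)(g-k)=\lambda\one_{g>f}\big(Q(g)-Q(f)\big)
\le\lambda\big(Q(g)-Q(k)+g\mathcal L|f-g|\big)\,.
$$
The assumption on $g$ makes $\langle v\rangle^2Q^\pm(g)$ and $\langle v\rangle^2Q^\pm(k)$
integrable. Hence $\langle v\rangle^2Q(g)$ and $\langle v\rangle^2Q(k)$ have integral $0$. In
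particular $g$ conserves mass and energy, so that $\iint\langle v\rangle^2(f-g)\le0$ by
(\ref{HThm}). Consequently
$$
\iint\langle v\rangle^2|f-g|(t)\le2\iint\langle v\rangle^2(g-k)(t)
\le C\int_0^t\!\!\iint\langle v\rangle^2|f-g|\,,
$$
and Gronwall's lemma concludes the proof.
\end{proof}

\end{document}
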